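\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,times}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cL{{\mathcal L}}
\def\dd{{\mathrm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\textsc{Walsh Semimartingales in Uniformly Elliptic Media,\\ and the Triple-Point Problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
By a theorem of Tsirel'son, which rests on the Walsh Brownian motion, three disjoint domains cannot have a part of their harmonic measures in common. We show that this fails for uniformly elliptic operators in divergence form. For every $d\ge3$ and every $N$ we construct a scalar conductivity on $\R^d$, bounded away from zero and infinity, and $N$ disjoint domains with the same boundary and equivalent elliptic measures. A locally Lipschitz function maps the associated diffusion onto a time-changed Walsh Brownian motion with $N$ rays. In the other direction, an ellipticity ratio $\Lambda$ allows at most $C_d\,\Lambda^{(d-1)/2}$ such domains, and at most two when $\Lambda$ is close to one.
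\end{abstract}

\section{Introduction and Summary}

Three questions motivate this paper: {\it Can a non-degenerate diffusion in Euclidean space branch, the way the \textsc{Walsh} Brownian motion branches at the origin? Can it enter three or more disjoint domains through the same boundary points? If it can, what limits the number of branches?}

The process of \textsc{Walsh} (1978) moves along rays and selects a ray at random for each excursion. It was characterized by \textsc{Barlow, Pitman \& Yor} (1989), and \textsc{Ichiba, Karatzas, Prokaj \& Yan} (2015) developed the stochastic equations of the larger class of \textsc{Walsh} semimartingales. \textsc{Tsirel'son} (1997) discovered that, with three or more rays, this process cannot live in a Brownian filtration; see also \textsc{Barlow, \'Emery, Knight, Song \& Yor} (1998). \textsc{Watanabe} (1999) found such branching in the filtration of a planar diffusion which is singular at one point.

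For Brownian motion, the second question is the {\it triple-point problem} of potential theory. \textsc{Bishop} (1991) bounded the number of disjoint domains whose harmonic measures have a common part. Whether three is already impossible was asked by him and by \textsc{Eremenko, Fuglede \& Sodin} (1994). \textsc{Tsirel'son} (1997) proved that it is, by means of his theorem on filtrations, and \textsc{Tolsa \& Volberg} (2018) gave an analytic proof by blow-up. Blow-up methods extend to coefficients of vanishing mean oscillation (\textsc{Azzam \& Mourgoglou} (2019)). Much of classical potential theory, including the \textsc{Harnack} inequality and the \textsc{Wiener} criterion, needs nothing beyond uniform ellipticity. We know of no earlier result that decides whether the same is true of the triple-point theorem.

We show that it is not. In every dimension $d\ge3$, any finite number of domains can share their elliptic measure, even in an isotropic medium. The corresponding diffusion has a \textsc{Walsh} semimartingale as a function of its current position. The number of branches is limited by the ellipticity ratio: it is always finite, it is two for ratios near one, and it tends to infinity with the ratio.

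The construction, Theorem \ref{main}, is the main contribution. Its geometry belongs to the family of the lakes of Wada (\textsc{Yoneyama} (1917)), quantitative versions of which were used for quasiregular maps by \textsc{Rickman} (1985) and \textsc{Drasin \& Pankka} (2015). The idea of designing coefficients so as to prescribe an elliptic measure goes back to \textsc{Caffarelli, Fabes \& Kenig} (1981), and was carried out for a planar \textsc{Cantor} set by \textsc{David \& Mayboroda} (2021). The upper bounds of Theorem \ref{bounds} adapt the growth argument of \textsc{Bishop} (1991) (see also \textsc{Eremenko \& Lewis} (1991)) and the blow-up argument of \textsc{Tolsa \& Volberg} (2018).

\medskip\noindent
{\it Preview:} Section \ref{sec:res} states the results and Section \ref{sec:disc} discusses them. The domains are built in Section \ref{sec:geo} and the conductivity in Section \ref{sec:cond}. The three theorems are proved in Section \ref{sec:pf}. An appendix, Section \ref{sec:app}, contains the estimates for a mixed boundary value problem.

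\section{The Setting and Results}\label{sec:res}

Let $d\ge3$, and let $A(\cdot)$ be a \textsc{Borel} field of symmetric matrices on $\R^d$ with
\begin{equation}\label{ell}
|\xi|^2\,\le\,\xi\cdot A(x)\,\xi\,\le\,\Lambda\,|\xi|^2,\qquad x,\xi\in\R^d .
\end{equation}
For $u\in H^1_{\rm loc}$ we write $\cL u:=\dv(A\nabla u)$, in the sense of distributions. We call $u$ a {\it solution} if $\cL u=0$, and a {\it subsolution} if $\cL u$ is a nonnegative measure. Let $X(\cdot)$ be the diffusion with generator $\cL/2$, and $\P_x$ its law when started at $x$.

We use the following classical facts (\textsc{Littman, Stampacchia \& Weinberger} (1963), \textsc{Aronson} (1967), \textsc{Fukushima, Oshima \& Takeda} (2011)). The transition density of $X(\cdot)$ has two-sided Gaussian bounds. A solution $u$ is continuous, and $u(X(\cdot))$ is a local martingale until $X(\cdot)$ leaves the open set where $\cL u=0$. For a domain $\Omega$ and $x\in\Omega$, the {\it elliptic measure} $\omega^x_\Omega$ is the exit distribution of $X(\cdot)$ from $\Omega$ under $\P_x$; its null sets do not depend on $x$. The \textsc{Green} function $G^x_\Omega$, extended by zero, belongs to $H^1_{\rm loc}(\R^d\setminus\{x\})$ and satisfies
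\begin{equation}\label{green}
\cL G^x_\Omega\,=\,\omega^x_\Omega-\delta_x .
\end{equation}

\begin{definition}\label{contact}
An {\it $N$-fold contact} for $A$ is a family of nonnegative subsolutions $u_1,\dots,u_N$ on some open set, such that $u_iu_j=0$ a.e.\ for $i\ne j$, and $\cL u_1\wedge\dots\wedge\cL u_N\neq0$. We denote by $N_*(d,\Lambda)$ the supremum of those $N$ for which some $A$ as in (\ref{ell}) has an $N$-fold contact.
\end{definition}

By (\ref{green}), any $N$ disjoint domains whose elliptic measures have a non-zero common part give an $N$-fold contact. The triple-point theorem corresponds to $N_*(d,1)=2$.

Next, we fix distinct unit vectors ${\bm e}_1,\dots,{\bm e}_N\in\R^2$ and positive weights $p_1,\dots,p_N$ with sum one. Let $Z(\cdot)$ be a continuous semimartingale on the union of the rays $[0,\infty)\,{\bm e}_i$, and write $Z=\sum_iR_i\,{\bm e}_i$, where $R_i\ge0$ and $R_iR_j=0$ for $i\neq j$. For a nonnegative continuous semimartingale $\Xi$, set $L^\Xi:=\int_0^\cdot{\bf 1}_{\{\Xi=0\}}\,\dd\Xi$. In the terminology of \textsc{Ichiba, Karatzas, Prokaj \& Yan} (2015), $Z(\cdot)$ is a {\it \textsc{Walsh} semimartingale} with driver $U(\cdot)$ and spinning measure $\sum_ip_i\delta_{{\bm e}_i}$, if $\|Z(\cdot)\|$ is the \textsc{Skorokhod} reflection of $U(\cdot)$, spends zero time at the origin, and
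\begin{equation}\label{walsh}
Z(\cdot)=Z(0)+\int_0^{\,\cdot}{\bf 1}_{\{Z(t)\ne0\}}\,\frac{Z(t)}{\|Z(t)\|}\,\dd U(t)+\Big(\sum_ip_i{\bm e}_i\Big)L^{\|Z\|}(\cdot),\qquad L^{R_i}=p_i\,L^{\|Z\|}.
\end{equation}
When $U(\cdot)$ is Brownian motion, these properties characterize the \textsc{Walsh} Brownian motion (Proposition 7.2 of that paper).

\subsection{The Main Results}

\begin{thm}\label{main}
{\bf Many Domains with the Same Elliptic Measure:} For every $d\ge3$ and $N\ge3$ there exist a constant $\Lambda<\infty$, a \textsc{Borel} function $a:\R^d\to[1,\Lambda]$, and disjoint domains $\Omega_1,\dots,\Omega_N$, such that the following hold for $\cL=\dv(a\nabla\,\cdot\,)$.

\smallskip\noindent
{\bf (i)} The set $\Gamma:=\R^d\setminus\bigcup_i\Omega_i$ is the boundary of each $\Omega_i$ and has zero \textsc{Lebesgue} measure. It carries a measure $\mu$ such that $\mu(B(\xi,r))\asymp r^D$ for all $\xi\in\Gamma$ and $r>0$, where $D\in(d-1,d)$.

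\smallskip\noindent
{\bf (ii)} With $\beta:=D-d+2$, there are locally Lipschitz functions $u_i\asymp\dist(\cdot,\Gamma)^\beta\,{\bf 1}_{\Omega_i}$ on $\R^d$ with
\begin{equation}\label{equal}
\cL u_1\,=\,\cL u_2\,=\,\cdots\,=\,\cL u_N\,=\,\mu .
\end{equation}

\noindent
{\bf (iii)} For every $i$ and every $x\in\Omega_i$, the elliptic measure $\omega^x_{\Omega_i}$ is equivalent to $\mu$.
\end{thm}

\begin{thm}\label{prob}
{\bf A \textsc{Walsh} Semimartingale as the Image of an Elliptic Diffusion:} In the setting of Theorem \ref{main}, and for any choice of rays and weights, let
$$Z(\cdot)\,:=\,\sum_{i=1}^Np_i\,u_i\big(X(\cdot)\big)\,{\bm e}_i .$$
Under every $\P_x$ this is a \textsc{Walsh} semimartingale with spinning measure $\sum_ip_i\delta_{{\bm e}_i}$. Its driver $U(\cdot)$ is a local martingale with $\langle U\rangle(\infty)=\infty$, and on the clock $\langle U\rangle$ the process $Z(\cdot)$ is a \textsc{Walsh} Brownian motion.
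\end{thm}

\begin{thm}\label{bounds}
{\bf The Number of Branches:} For every $d\ge3$ there are positive constants $C_d$, $\varepsilon_d$ such that:

\smallskip\noindent
{\bf (i)} $N_*(d,\Lambda)\le C_d\,\Lambda^{(d-1)/2}$ for all $\Lambda\ge1$.

\smallskip\noindent
{\bf (ii)} $N_*(d,\Lambda)=2$ for $\Lambda\le1+\varepsilon_d$. Moreover, no continuous $A$ has a threefold contact.

\smallskip\noindent
{\bf (iii)} $N_*(d,\Lambda)\to\infty$ as $\Lambda\to\infty$.
\end{thm}

\section{Discussion and Ramifications}\label{sec:disc}

Think of $u_i$ as a voltage in $\Omega_i$, and of $a\nabla u_i$ as a current. Equation (\ref{equal}) prescribes on $\Gamma$ both the voltage, zero, and the flux, $\mu$. The conductivity has to be designed so that this overdetermined problem is solvable, with bounds that do not deteriorate at small scales.

We slice $\Omega_i$ into layers of two kinds, which alternate as the distance to $\Gamma$ grows. A {\it chamber} has a large, constant conductivity and may have any topology. It smooths the current that crosses it and causes only a small change of voltage. A {\it valve} is a thin product layer. Its conductivity is adjusted to the current that arrives, so that the voltage rises by nearly the same amount everywhere. We feed in the measure $\mu$ at $\Gamma$ and follow the current outward. Each layer displaces the current by a distance comparable to its own scale, and these scales form a geometric sequence. Thus the flux density remains comparable to that of $\mu$ at every scale, and this keeps the conductivities of the valves bounded.

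\subsection{Brownian Motion in a Bounded Potential}

A time-change with bounded rate turns $X(\cdot)$ into the diffusion with generator $(2a)^{-1}\dv(a\nabla\,\cdot\,)$. Formally, this is the solution of $\dd Y=\dd W+\frac12\nabla\log a(Y)\,\dd t$, a Brownian motion in a bounded potential. The two processes have the same harmonic functions, so Theorem \ref{prob} applies to both.

\textsc{Tsirel'son} (1997) and \textsc{Barlow, \'Emery, Knight, Song \& Yor} (1998) proved the following. If $N\ge3$ continuous, nonnegative processes start at zero, have zero pairwise products, and have differences that are local martingales of a Brownian filtration, then they vanish identically. The processes $u_i(X(\cdot))$, with $X(0)\in\Gamma$, do not vanish. Hence neither diffusion, started on $\Gamma$, can be realized as a \textsc{Markov} process with its given semigroup relative to a Brownian filtration of any dimension.

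\subsection{Unique Continuation, and the Plane}

The function $u_1-u_2$ is a non-zero solution on $\R^d$ that vanishes on the open set $\Omega_3$. Theorem \ref{main} therefore contains a failure of unique continuation, a phenomenon found by \textsc{Pli\'s} (1963) and \textsc{Miller} (1974). In the plane, unique continuation holds for all bounded, measurable, uniformly elliptic coefficients (see \textsc{Alessandrini} (2012)). Thus (\ref{equal}) is impossible for $d=2$, $N\ge3$.

\subsection{Open Questions}

\noindent$\bullet$ What is the order of growth of $N_*(d,\Lambda)$? Our construction gives no explicit value of $\Lambda$, and we do not know whether the exponent in Theorem \ref{bounds}(i) is sharp.

\smallskip\noindent$\bullet$ Is there an analogue of Theorem \ref{prob} for a driftless \textsc{It\^o} equation with bounded, measurable, uniformly elliptic dispersion? Our method uses the divergence structure throughout.

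\section{Many Domains with One Boundary}\label{sec:geo}

In this section and the next, $d\ge3$ and $N\ge3$ are fixed. The letters $c,C$ stand for positive constants that depend only on $d$, $N$ and on their displayed arguments. In this section, distances are measured in the maximum norm.

We choose an odd integer $q\ge32N$ so large that $n_0:=2dq^{d-1}+dNq\le(q/4)^d$, and set
$$m:=q^d-n_0,\qquad D:=\frac{\log m}{\log q}\in(d-1,d),\qquad \ell_k:=q^{-k},\quad k\in\Z .$$
A {\it $k$-cube} is a closed cube with side $\ell_k$ and center in $\ell_k\Z^d$. It has $q^d$ {\it children}, which are $(k+1)$-cubes, labeled by $z\in\{1,\dots,q\}^d$. Two $k$-cubes are {\it adjacent} if they share a facet. A {\it chain} is a sequence of successively adjacent cubes.

\subsection{The Coloring}

A {\it coloring of level $k$} declares each $k$-cube to be either white or of one of the colors $1,\dots,N$, in such a way that cubes of different colors are disjoint. Let $T^i_k$ be the union of the cubes of color $i$. We refine a coloring as follows. The children of a colored cube inherit its color. The children of a white cube $Q$ remain white, with these exceptions.

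\smallskip\noindent
{\bf (R1)} {\it Coating.} A child that meets $T_k^i$ receives the color $i$.

\smallskip\noindent
{\bf (R2)} {\it Crosses.} The child $(4i,\dots,4i)$, called the $i$-th {\it hub} of $Q$, receives the color $i$. So does the straight row of children running from this hub to a facet of $Q$, called an {\it arm}, whenever the $k$-cube across that facet is white or has color $i$.

\smallskip\noindent
{\bf (R3)} {\it Padding.} The first two rules color at most $n_0$ children. The children in the block $\{4N,\dots,4N+\lfloor q/4\rfloor\}^d$ now receive the color $N$, in lexicographic order, until exactly $n_0$ children are colored.

\smallskip
The result is a coloring of level $k+1$. Indeed, let $i<j$. Cubes that inherit the color $i$, or get it from (R1), lie within $\ell_{k+1}$ of $T^i_k$, while $\dist(T^i_k,T^j_k)\ge\ell_k$. A cube that gets one of these two colors from (R2) or (R3) is at distance at least $3\ell_{k+1}$ from the $k$-cubes of the other color. Finally, suppose two cubes get the colors $i$ and $j$ from (R2) or (R3). Since $d\ge3$, there is a coordinate in which the first has label $4i$ and the second has a label in $[4j,\,3q/8]$, so the two cubes are disjoint.

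The central child of a white cube is white. Start at level $-n$ with all cubes white, refine indefinitely, and let $n\to\infty$. The rules are local, so a diagonal argument produces colorings of all levels $k\in\Z$, each the refinement of the previous one, in which the cubes centered at the origin are white. We fix these colorings and set
$$\Omega_i:=\bigcup_kT^i_k,\qquad\Gamma:=\bigcap_k\,\big(\text{union of the white $k$-cubes}\big).$$
The rule (R1) gives
\begin{equation}\label{coat}
\{x:\dist(x,T^i_k)\le\ell_{k+1}\}\subset T^i_{k+1},\qquad\text{hence}\qquad\dist(T^i_k,\Gamma)\ge\ell_{k+1}.
\end{equation}
Thus the $\Omega_i$ are open and disjoint, and $\Gamma$ is the complement of their union. Every white cube has exactly $m$ white children, and a child of each color. Consequently $\partial\Omega_i=\Gamma$, and $\Gamma$ is \textsc{Lebesgue}-null. Spread the mass $m^{-k}$ uniformly over each white $k$-cube. As $k\to\infty$, these measures converge vaguely to a measure $\mu$ on $\Gamma$ with
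\begin{equation}\label{reg}
\mu\big(B(\xi,r)\big)\asymp r^D,\qquad\xi\in\Gamma,\ r>0 .
\end{equation}

Call a colored cube {\it new} if its parent is white.

\begin{lm}\label{chains}
{\bf Chains:} Let $R\ge1$.

\noindent
(a) Two white $k$-cubes at distance at most $R\ell_k$ are joined by a chain of at most $C(R)$ white $k$-cubes.

\noindent
(b) Two new $(k+1)$-cubes of color $i$ at distance at most $R\ell_k$ are joined by a chain of at most $C(R)$ new $(k+1)$-cubes of color $i$.
\end{lm}

\noindent{\it Proof of Part (a):}
We first connect any white child $z$ of a white cube to the child $(q-1,\dots,q-1)$, through white children. Replacing a coordinate $1$ by $2$, or $q$ by $q-1$, leads from a white child to a white child. So we may assume that all coordinates of $z$ lie in $[2,q-1]$. Increase by one each coordinate that belongs to $\{4,8,\dots,4N\}$. Then raise the coordinates to $q-1$ by unit steps, one coordinate after another, leaving for last a coordinate smaller than $4N$ if there is one.

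No cube on this route is coated. None is on a cross: a move of the first kind can end on a cross only if it starts on that cross, and afterwards at most one coordinate lies in $\{4,8,\dots,4N\}$. None is padded. If $z$ is in the block, this is because the route is increasing and the padding is an initial segment of the block; otherwise, the route never enters the block.

\smallskip\noindent$\bullet$
If two white cubes are adjacent, their children at the center of the common facet are white and adjacent. Thus, if two white cubes are joined by a white chain of length $n$, any of their white children are joined by a white chain of length at most $nq^d$.

\smallskip\noindent$\bullet$
Take $j$ with $q^j>R$. The ancestors at level $k-j$ of the two given cubes are white and have a point $x$ in common. By (R1), all the $(k-j-1)$-cubes that contain $x$ are white. These cubes, at most $2^d$ in number, are connected by chains among themselves. Descending $j+1$ levels, we obtain (a). \qed

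\medskip\noindent{\it Proof of Part (b):}
The $i$-th hubs of adjacent white cubes are joined by two arms. By (a), it is enough to join each new cube $Q$ of color $i$ to an $i$-th hub, by a chain of boundedly many new cubes of color $i$. This is clear for arms and for padding.

Suppose $Q$ is coated, and pick $x\in Q\cap T_k^i$. All the $(k+1)$-cubes that contain $x$ have color $i$, and at least one of them is not new. Hence, among them, a chain of new cubes leads from $Q$ to a new cube $Q'$ adjacent to one which is not new. The parent of $Q'$ then shares a facet with a $k$-cube of color $i$. The whole layer of its children along this facet is coated; this layer contains $Q'$ and the end of an arm of color $i$. \qed

\subsection{Valves and Chambers}

We fix a color and drop it from the notation. Let $\eta$ be a smooth probability density supported in $[-1/4,1/4]$, and let $f_k$ be the convolution of ${\bf 1}_{T_k}$ with $\prod_{j=1}^d\ell_{k+1}^{-1}\,\eta(x_j/\ell_{k+1})$. By (\ref{coat}), $f_{k+1}=1$ in a neighborhood of the support of $f_k$.

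These functions are of {\it finite type}: after dilation by $1/\ell_k$ and an integer translation, there are only finitely many possibilities for the pair $(f_k,f_{k+1})$ in a cube of any given size, whatever the level and the color. By \textsc{Sard}'s theorem and compactness, there is therefore an interval $[c_1,c_2]\subset(0,1)$ that contains no critical value of any $f_k$. We define the {\it valves}, the {\it chambers} and their boundary surfaces by
$$V_k:=\{c_1\le f_k\le c_2\},\qquad O_k:=\{f_k<c_1,\ f_{k+1}>c_2\},\qquad S_k:=\{f_k=c_1\},\qquad S'_k:=\{f_k=c_2\}.$$
The valves and chambers partition $\Omega$. Moving away from $\Gamma$, one meets in turn
$$\cdots,\ S_{k+1},\ V_{k+1},\ S'_{k+1},\ O_k,\ S_k,\ V_k,\ \cdots .$$
By finite type, $|\nabla f_k|\asymp1/\ell_k$ on $V_k$, and all these sets are uniformly smooth at their own scale. The gradient lines of $f_k$ foliate $V_k$ and run from $S_k$ to $S_k'$.

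\begin{lm}\label{chambers}
(a) We have $\dist(\cdot,\Gamma)\asymp\ell_k$ on $V_k\cup O_k$, and $\dist(S_k,S'_{k+1})\ge c\ell_k$. Every point of $\Gamma\cup\overline O_k$ lies within $C\ell_k$ of both $S_k$ and $S'_{k+1}$.

\noindent
(b) Two points of $\overline O_k$ at distance at most $R\ell_k$ are joined in $\overline O_k$ by a path of length at most $C(R)\ell_k$. In particular, $\Omega$ is connected.
\end{lm}

\noindent{\it Proof:}
(a) The lower bounds follow from (\ref{coat}). A point of $V_k\cup\overline O_k$ has $f_k<1$, so it lies within $C\ell_k$ of the complement of $\Omega$, hence of $\Gamma$. At a point of $\Gamma$ we have $f_k=f_{k+1}=0$. The white $(k-1)$-cube containing this point also contains a hub, at whose center $f_k=f_{k+1}=1$. The segment between these two points crosses $S_k$ and $S'_{k+1}$.

(b) A point $x\in\overline O_k$ lies in a box of side $\ell_{k+1}$ centered at a vertex $y$ of the $(k+1)$-cubes. The corners of this box are centers of $(k+1)$-cubes. Because the mollifier is a product, $f_k$ and $f_{k+1}$ are monotone along every segment in the box that is parallel to an axis.

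If $y\notin T_k$, then $f_k=0$ on the box, and we move from $x$ to a corner, one coordinate at a time, without decreasing $f_{k+1}$. If $y\in T_k$, then $f_{k+1}=1$ on the box, and we move to a corner without increasing $f_k$. In either case we stay in $\overline O_k$ and reach the center of a new $(k+1)$-cube of our color. On the segment between the centers of two adjacent such cubes, $f_k=0$ and $f_{k+1}=1$. Lemma \ref{chains}(b) now gives the path. Consecutive chambers are joined through a valve, so $\Omega$ is connected. \qed

\section{The Construction of the Conductivity}\label{sec:cond}

We keep the color fixed, and return to the Euclidean norm. Surface measure is denoted by $\sigma$. Fluxes are counted as positive in the direction away from $\Gamma$. The aim of this section is the following.

\begin{prop}\label{realize}
There exist a \textsc{Borel} function $a\asymp1$ on $\Omega$, and a locally Lipschitz function $u\asymp\dist(\cdot,\Gamma)^\beta\,{\bf 1}_\Omega$ on $\R^d$, such that $\dv(a\nabla u\,{\bf 1}_\Omega)=\mu$ in $\R^d$.
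\end{prop}

\subsection{One Stage}

Fix $k$ and dilate space by $1/\ell_k$. We abbreviate
$$V=V_{k+1},\quad O=O_k,\quad S^-=S_{k+1},\quad S'=S'_{k+1},\quad S^+=S_k,\quad g=\frac{f_{k+1}-c_1}{c_2-c_1}\ \text{ on }V.$$
With $\alpha=1/2$, let $\|\cdot\|_\alpha$ and $\|\cdot\|_{1,\alpha}$ denote the suprema of the local $C^\alpha$ and $C^{1,\alpha}$ norms. The next lemma is proved in Section \ref{sec:app}.

\begin{lm}\label{kernel}
{\bf The Chamber:} There is a kernel $P:S'\times S^+\to(0,\infty)$ such that
\begin{equation}\label{P}
\int_{S^+}P(y,x)\,\sigma(\dd x)=1,\qquad P(y,x)+|\nabla_xP(y,x)|\le Ce^{-c|x-y|},\qquad P(y,x)\ge c(R)\ \text{ if }|x-y|\le R,
\end{equation}
with the following property. For every $h\ge0$ on $S'$ with $\|h\|_\alpha<\infty$, there is a harmonic function $v\ge0$ in $O$ with $v=0$ on $S^+$ and $\|v\|_{1,\alpha}\le C\|h\|_\alpha$, such that $-\nabla v$ has flux density $h$ through $S'$ and flux density
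\begin{equation}\label{out}
\rho^+(x)=\int_{S'}P(y,x)\,h(y)\,\sigma(\dd y)
\end{equation}
through $S^+$. On uniformly bounded data, the map $h\mapsto v$ is continuous for locally uniform convergence.
\end{lm}

\begin{lm}\label{valve}
{\bf The Valve:} Let $M\ge1$, and let $\rho$ be a function on $S^-$ with $\rho\ge1/M$ and $\|\rho\|_\alpha\le M$. There exist functions $a$ and $u$ on $V\cup\overline O$ with these properties.

\noindent
(a) The function $u$ is continuous, takes values in $[q^{-\beta},1]$, and equals $q^{-\beta}$ on $S^-$ and $1$ on $S^+$. On each of $V$ and $O$ we have $a\ge c(M)$ and $\|a\|_\alpha+\|u\|_{1,\alpha}\le C(M)$.

\noindent
(b) The current $J:=a\nabla u$ is divergence-free in the interior of $V\cup\overline O$. Its flux density is $\rho$ through $S^-$, a positive function $h$ through $S'$, and the function $\rho^+$ of (\ref{out}) through $S^+$.

\noindent
(c) On $V$ we have $|J|\le C_0\,J\cdot\nabla g$, where $C_0$ does {\rm not} depend on $M$.
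\end{lm}

\noindent{\it Proof:}
Let ${\bm n}:=\nabla g/|\nabla g|$, which is normal to both $S^-$ and $S'$. Integrating along the gradient lines of $g$, we find a uniformly smooth function $b\asymp1$ on $V$ with $\dv(b\nabla g)=0$. Any continuous function $\theta$ on $S^-$ is extended to $V$ so as to be constant on these lines; then $\dv(\theta b\nabla g)=0$ in the sense of distributions.

Let $\mathcal K$ be the set of functions $w$ on $V$ with $\|w\|_{1,\alpha}\le\eta_0$. Here $\eta_0>0$ is so small, depending only on $d$ and $N$, that $|\nabla w|\le|\nabla g|/2$ for all $w\in\mathcal K$. Given $w\in\mathcal K$, we define successively
\begin{equation}\label{theta}
\theta:=\frac{\rho}{b\,\partial_{\bm n}(g+w)}\quad\text{on }S^-,\qquad\quad h:=\theta\,b\,\partial_{\bm n}(g+w)\quad\text{on }S',
\end{equation}
and the function $v$ of Lemma \ref{kernel} for this $h$. Then $\theta\ge c(M)$, and $\|\theta\|_\alpha+\|h\|_\alpha+\|v\|_{1,\alpha}\le C(M)$. For a constant $\varepsilon>0$, let $\widetilde w$ be the bounded solution of
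$$\dv(\theta b\nabla\widetilde w)=0\ \text{ in }V,\qquad\widetilde w=0\ \text{ on }S^-,\qquad\widetilde w=-\varepsilon v\ \text{ on }S'.$$
It exists, with $|\widetilde w|\le\varepsilon\sup v$, by exhaustion and the maximum principle. It is unique. Indeed, the gradient lines have bounded length, so the \textsc{Poincar\'e} inequality holds for functions that vanish on $\partial V$; testing the equation for the difference $z$ of two solutions with $e^{-\lambda|x|}z$, for small $\lambda>0$, gives $z=0$.

The \textsc{Schauder} estimates up to the boundary (\textsc{Gilbarg \& Trudinger} (2001), section 8.11) give $\|\widetilde w\|_{1,\alpha}\le C(M)\,\varepsilon$. We fix $\varepsilon=\varepsilon(M)$ so small that $\widetilde w\in\mathcal K$ and $\varepsilon v\le1/2$ for every $w\in\mathcal K$.

\smallskip\noindent$\bullet$
The set $\mathcal K$ is convex, and compact for local $C^1$ convergence. If $w_n\to w$ in $\mathcal K$, the corresponding $\theta_n,h_n,v_n$ converge locally uniformly. Every limit point of $\widetilde w_n$ then solves the problem that defines $\widetilde w$, so $\widetilde w_n\to\widetilde w$. By the \textsc{Schauder-Tychonoff} theorem, the map $w\mapsto\widetilde w$ has a fixed point $w$. With $\kappa:=1-q^{-\beta}$ we set
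$$u:=q^{-\beta}+\kappa\,(g+w),\quad a:=\frac{\theta b}{\kappa}\quad\text{in }V;\qquad\qquad u:=1-\kappa\,\varepsilon v,\quad a:=\frac1{\kappa\,\varepsilon}\quad\text{in }O.$$
The two expressions for $u$ agree on $S'$, and $g+w$ increases along the gradient lines of $g$; this gives (a). The current is $\theta b\nabla(g+w)$ in $V$ and $-\nabla v$ in $O$. Both fields are divergence-free, and by (\ref{theta}) they have the same flux through $S'$; this gives (b). Finally, $|\nabla w|\le|\nabla g|/2$ implies $|J|\,|\nabla g|\le3\,J\cdot\nabla g$ on $V$, whence (c). \qed

\subsection{Proof of Proposition \ref{realize}}

We return to the original units. The kernel of $O_k$ becomes $P_k(y,x):=\ell_k^{1-d}P(y/\ell_k,x/\ell_k)$. Lemma \ref{valve}, applied at stage $k$, is brought back to these units by replacing $a$ and $u$ with $a(\cdot/\ell_k)$ and $\ell_k^\beta\,u(\cdot/\ell_k)$. Flux densities are thereby multiplied by $\ell_k^{\beta-1}$.

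Fix $n\in\mathbb N$. Let $\nu_n$ be the image of $\mu$ under a \textsc{Borel} map $\Gamma\to S'_{n+1}$ that moves points by at most $C\ell_n$; such a map exists by Lemma \ref{chambers}(a). We want to continue by descending induction on $k\le n$, as follows. Given the measure $\nu_k$ on $S'_{k+1}$, put
$$\rho_k(x):=\int P_k(y,x)\,\nu_k(\dd y),\qquad x\in S_k .$$
Then apply Lemma \ref{valve} at stage $k-1$, with incoming flux density $\rho_k$, and let $\nu_{k-1}:=h\,\sigma$ be the resulting flux through $S_k'$. We must show that one value of $M$ serves at all stages.

\smallskip\noindent$\bullet$ {\it Displacement of the flux.}
Call $\psi:\R^d\to(0,\infty)$ a {\it $\lambda$-weight} if it is Lipschitz, decays exponentially at infinity, and satisfies $|\nabla\psi|\le\lambda\psi$. Write $s\approx_\tau t$ if $e^{-C\tau}t\le s\le e^{C\tau}t$. Throughout this step and the next, constants do not depend on the values of $M$ used so far. Fix $\lambda_0>0$ smaller than half the decay rate in (\ref{P}), and let $\psi$ be a $\lambda$-weight with $\lambda\ell_k\le\lambda_0$.

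Since $\psi(x)/\psi(y)$ lies between $e^{-\lambda|x-y|}$ and $e^{\lambda|x-y|}$, the first two properties in (\ref{P}) give
\begin{equation}\label{step1}
\int_{S_k}\psi\,\rho_k\,\dd\sigma\ \approx_{\lambda\ell_k}\ \int\psi\,\dd\nu_k .
\end{equation}
In the valve $V_k$, let $g:=(f_k-c_1)/(c_2-c_1)$. By Lemma \ref{valve}(c), the function $\psi\,e^{C\lambda\ell_kg}$ is nondecreasing along $J$, and $\psi\,e^{-C\lambda\ell_kg}$ is nonincreasing along $J$. As $\dv J=0$, the divergence theorem gives
\begin{equation}\label{step2}
\int\psi\,\dd\nu_{k-1}\ \approx_{\lambda\ell_k}\ \int_{S_k}\psi\,\rho_k\,\dd\sigma .
\end{equation}
Also $\int\psi\,\dd\nu_n\approx_{\lambda\ell_n}\int\psi\,\dd\mu$. Now $\sum_{j\ge k}\ell_j\le2\ell_k$. Thus, once the induction has produced $\nu_k$, multiplication of these relations over the levels between $n$ and $k$ yields
\begin{equation}\label{key}
\int\psi\,\dd\nu_k\ \approx_{\lambda\ell_k}\int\psi\,\dd\mu,\qquad\quad\int_{S_k}\psi\,\rho_k\,\dd\sigma\ \approx_{\lambda\ell_k}\int\psi\,\dd\mu\qquad\quad(\lambda\ell_k\le\lambda_0).
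\end{equation}

\noindent$\bullet$ {\it Bounds on the flux density.}
Let $x\in S_k$, so that $\dist(x,\Gamma)\le C\ell_k$. From (\ref{key}) and (\ref{reg}),
\begin{equation}\label{mass}
\int e^{-s|x-y|/\ell_k}\,\nu_k(\dd y)\ \asymp\ \ell_k^D,\qquad s\in\{\lambda_0/2,\,\lambda_0\}.
\end{equation}
Together with (\ref{P}), this gives $\rho_k(x)+\ell_k|\nabla\rho_k(x)|\le C\ell_k^{1-d+D}=C\ell_k^{\beta-1}$. In the integral (\ref{mass}) with $s=\lambda_0$, the region $|x-y|>R\ell_k$ contributes at most $Ce^{-\lambda_0R/2}\ell_k^D$, by the case $s=\lambda_0/2$. Hence $\nu_k(B(x,R\ell_k))\ge c\,\ell_k^D$ for a large constant $R$. The lower bound in (\ref{P}) now gives $\rho_k(x)\ge c\,\ell_k^{\beta-1}$.

Therefore $\rho_k$, after rescaling, satisfies the hypotheses of Lemma \ref{valve} with a constant $M$ that depends only on $d$ and $N$. The induction continues for all $k\le n$, with this one value of $M$.

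\smallskip\noindent$\bullet$ {\it Passage to the limit.}
We have obtained functions $a$ and $u$ on $\{f_n\ge c_1\}$. The pieces fit together, since both stages adjacent to $S_k$ give $u=\ell_k^\beta$ and the flux density $\rho_k$ there. The bounds of Lemma \ref{valve}(a) do not depend on $n$. Let $n\to\infty$ along a subsequence for which $a$, $u$ and $\nabla u$ converge locally uniformly on each closed valve and chamber.

In the limit, $J=a\nabla u$ is divergence-free in $\Omega$. By dominated convergence, its flux densities $\rho_k$ satisfy (\ref{key}) for every $k\in\Z$. By Lemmas \ref{valve}(a) and \ref{chambers}(a),
$$a\asymp1,\qquad u\asymp\dist(\cdot,\Gamma)^\beta,\qquad|\nabla u|\le C\dist(\cdot,\Gamma)^{\beta-1}\qquad\text{in }\Omega .$$
Since $\beta>1$, the extension of $u$ by zero is locally Lipschitz on $\R^d$.

Let $\phi\in C_c^\infty(\R^d)$. For small $t>0$, both $e^{-|x|}$ and $e^{-|x|}+t\phi$ are $2$-weights. Thus (\ref{key}) gives $\int_{S_k}\phi\rho_k\,\dd\sigma\to\int\phi\,\dd\mu$ as $k\to+\infty$. The sets $\{f_k>c_1\}$ increase to $\Omega$, so
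$$\int_\Omega J\cdot\nabla\phi\,\dd x=\lim_{k\to\infty}\int_{\{f_k>c_1\}}J\cdot\nabla\phi\,\dd x=-\lim_{k\to\infty}\int_{S_k}\phi\,\rho_k\,\dd\sigma=-\int\phi\,\dd\mu .$$
This proves the proposition. \qed

\section{The Proofs of Theorems \ref{main}, \ref{prob} and \ref{bounds}}\label{sec:pf}

\noindent{\bf Proof of Theorem \ref{main}:}
Part (i) was established in Section \ref{sec:geo}. Apply Proposition \ref{realize} to each color. The domains are disjoint, so the $N$ conductivities define one function $a$, which we set equal to $1$ on the null set $\Gamma$. We multiply $a$ by a constant, and divide each $u_i$ by the same constant, to arrange $a\ge1$. This proves (ii). For (iii), write $\Omega=\Omega_i$, $u=u_i$ and $\omega^x=\omega^x_\Omega$.

\smallskip\noindent$\bullet$
We show that $\omega^x\ll\mu$. Let $B\subset\Omega$ be a closed ball centered at $x$, and choose $K$ with $G:=G^x_\Omega\le Ku$ on $\partial B$. Up to the exit time from $\Omega$, the process $u(X(\cdot))$ is a nonnegative supermartingale. The strong \textsc{Markov} property at the hitting time of $B$ therefore gives $G\le Ku$ on $\Omega\setminus B$.

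Thus $Ku-G$ is continuous and nonnegative on $\R^d\setminus B$, is a solution in $\Omega\setminus B$, and vanishes outside $\Omega$. Such a function is a subsolution on $\R^d\setminus B$. By (\ref{green}) and (\ref{equal}), $\omega^x\le K\mu$.

\smallskip\noindent$\bullet$
We show that $\mu\ll\omega^x$. Let $F\subset\Gamma$ be compact with $\omega^x(F)=0$. Take open balls with $F\subset B_1$ and $\overline B_1\subset B_2$, and $\chi\in C_c^\infty(B_2)$ equal to one near $\overline B_1$. Put $\Omega':=\Omega\cap B_2$. For $\phi\in C_c^\infty(B_1)$, let $H$ be the solution in $\Omega'$ with $H-\phi\in H^1_0(\Omega')$. Since $\chi u\in H^1_0(\Omega')$, and $u$ is a solution in $\Omega'$,
$$\int\phi\,\dd\mu=-\int_{\Omega'}a\nabla(\chi u)\cdot\nabla\phi=\int_{\Omega'}a\nabla(\chi u)\cdot\nabla(H-\phi)=\int_{\Omega'}a\,(u\nabla H-H\nabla u)\cdot\nabla\chi .$$
Near the support of $\nabla\chi$, the function $H$ has zero boundary values. The \textsc{Caccioppoli} inequality bounds the last integral by $K'\|H\|_{L^2(\Omega')}$, with $K'$ independent of $\phi$. Now let $\phi\downarrow{\bf 1}_F$. Then $H(y)$ decreases to $\omega^y_{\Omega'}(F)\le\omega^y(F)=0$, and so $\mu(F)=0$. \qed

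\medskip\noindent{\bf Proof of Theorem \ref{prob}:}
Put $Y_i:=u_i(X(\cdot))$. By (\ref{equal}), $u_i-u_j$ is a solution on $\R^d$, so $Y_i-Y_j$ is a continuous local martingale. For $j\ne i$ we have $Y_i=(Y_i-Y_j)^+$, and \textsc{Tanaka}'s formula gives
$$Y_i=Y_i(0)+M_i+K_i,\qquad M_i:=\int_0^{\,\cdot}{\bf 1}_{\{Y_i>0\}}\,\dd(Y_i-Y_j).$$
Here $K_i$ is continuous, increasing, and flat off $\{Y_i=0\}$. The difference $K_i-K_j$ is a local martingale of finite variation, so all the $K_i$ equal one process $K$. This process is flat off $\{Z=0\}$.

Set $U:=\|Z(0)\|+\sum_ip_iM_i$. Then $\|Z\|=U+K$ is the \textsc{Skorokhod} reflection of $U$, and $L^{\|Z\|}=K$. For $R_i=p_iY_i$ we have $L^{R_i}=p_iK$ and $\dd R_i={\bf 1}_{\{R_i>0\}}\dd U+p_i\,\dd K$, which is (\ref{walsh}). The process $Z$ spends zero time at the origin, because $\Gamma$ is \textsc{Lebesgue}-null.

\smallskip\noindent$\bullet$
Every ball of radius $r$ contains a colored cube of side at least $cr$. On this cube $\sum_iu_i\ge cr^\beta$, by (\ref{coat}). The Gaussian lower bound provides $c'>0$ such that $\P_x(\|Z(r^2)\|\ge c'r^\beta)\ge c'$ for all $x$ and $r$. Hence the event $\{\sup_t\|Z(t)\|=\infty\}$ has probability at least $c'$ under every $\P_x$. By the \textsc{Markov} property and \textsc{L\'evy}'s zero-one law, it has probability one. So $U$ is unbounded, and $\langle U\rangle(\infty)=\infty$.

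The process $Z$ is constant on every interval on which $\langle U\rangle$ is constant. On the clock $\langle U\rangle$, the driver becomes a Brownian motion, (\ref{walsh}) is preserved, and the radial part is a reflecting Brownian motion. The time-changed process is therefore a \textsc{Walsh} Brownian motion. \qed

\medskip\noindent{\bf Proof of Theorem \ref{bounds}:}
Part (iii) follows from Theorem \ref{main}, since $N_*$ is nondecreasing in $\Lambda$. The functions $x_1^+$ and $x_1^-$ show that $N_*\ge2$.

Consider an $N$-fold contact, and put $\mu_i:=\cL u_i$ and $\tau:=\sum_i\mu_i$. On a set of positive $\tau$-measure, all the densities $\dd\mu_i/\dd\tau$ are positive. By the \textsc{Besicovitch} differentiation theorem, this set contains a \textsc{Lebesgue} point of all the densities at which $\tau$ has positive lower density with respect to \textsc{Lebesgue} measure. We take this point as the origin, and write $B_r$ for the balls around it. Then
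\begin{equation}\label{point}
\liminf_{r\downarrow0}\frac{\mu_i(B_r)}{r^d}>0,\qquad\quad\lim_{r\downarrow0}\,\bigg\|\frac{\mu_i|_{B_r}}{\mu_i(B_r)}-\frac{\tau|_{B_r}}{\tau(B_r)}\bigg\|_{\rm TV}=0,\qquad i=1,\dots,N .
\end{equation}

\noindent
{\bf (i)} We may assume $N\ge4$. Let $E_i(r):=\int_{B_r}A\nabla u_i\cdot\nabla u_i$. Testing $\cL u_i=\mu_i$ with a cut-off function gives $\mu_i(B_{r/2})\le C_d\,\Lambda^{1/2}r^{d/2-1}E_i(r)^{1/2}$. Thus (\ref{point}) implies
\begin{equation}\label{energy}
\liminf_{r\downarrow0}\,r^{-(d+2)}E_i(r)>0 .
\end{equation}
For almost every small $r$, the subsolution property gives
$$E_i(r)\le\int_{\partial B_r}u_i\,A\nabla u_i\cdot\frac x{r}\,\dd\sigma\le\Lambda^{1/2}\,\|u_i\|_{L^2(\partial B_r)}\,E_i'(r)^{1/2}.$$
For at least $N/2$ indices $i$, the set $\{u_i>0\}$ occupies a fraction at most $2/N$ of $\partial B_r$. For these indices, the \textsc{Faber-Krahn} inequality on the sphere gives $\|u_i\|_{L^2(\partial B_r)}\le C_d\,rN^{-1/(d-1)}E_i'(r)^{1/2}$. Hence
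$$\sum_{i=1}^N\frac{r\,E_i'(r)}{E_i(r)}\ \ge\ c_d\,\Lambda^{-1/2}\,N^{1+1/(d-1)} .$$
Integrating in $r$ and comparing with (\ref{energy}), we obtain $c_d\,\Lambda^{-1/2}N^{1/(d-1)}\le d+2$.

\smallskip\noindent
{\bf (ii)} Take $N=3$ and $\Lambda\le2$, and let $m_i(r):=\operatorname{ess\,sup}_{B_r}u_i<\infty$. By the \textsc{Caccioppoli} inequality, $\mu_i(B_r)\le C_d\,r^{d-2}m_i(2r)$. So (\ref{point}) shows that the product $\Pi(r):=m_1(r)m_2(r)m_3(r)$ satisfies $\liminf_{r\downarrow0}r^{-6}\,\Pi(r)>0$. Consequently there are arbitrarily small $r$ with $\Pi(8r)\le8^7\,\Pi(r)$. As each $m_i$ is nondecreasing, such $r$ satisfy $m_i(8r)\le8^7m_i(r)$ for all $i$.

Suppose now that, for every $n$, there is a threefold contact for some $A$ with ratio $\Lambda\le1+1/n$. For the $n$-th contact choose such an $r$, so small that the total variation distances in (\ref{point}) at radius $6r$ are at most $1/n$. Put $w^n_i:=u_i(r\,\cdot)/m_i(r)$. These subsolutions are bounded by $8^7$ on $B_8$, hence bounded in $H^1(B_7)$. Their supremum over $B_1$ is one, so their norms in $L^2(B_2)$ are bounded below, by the local maximum principle.

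Along a subsequence, $w^n_i\to w_i$ in $L^2(B_7)$ and weakly in $H^1(B_7)$. The limits are nonnegative, satisfy $w_iw_j=0$ for $i\ne j$, and do not vanish identically on $B_2$. The coefficients converge uniformly to the identity. By the choice of $r$, we have $\Delta w_i=t_i\,\nu$ in $B_6$, for one measure $\nu$ and constants $t_i\ge0$.

If some $t_i$ were zero, $w_i$ would be harmonic, hence strictly positive in $B_6$, and the other two functions would vanish there. So all $t_i$ are positive. Then $w_1/t_1-w_2/t_2$ is harmonic in $B_6$ and vanishes on $\{w_3>0\}$, a set of positive measure. By analyticity it vanishes identically, which forces $w_1=w_2=0$ in $B_6$. This contradiction proves the existence of $\varepsilon_d$.

Finally, suppose a continuous $A$ had a threefold contact. Restrict it to a small ball around a point in the support of $\mu_1\wedge\mu_2\wedge\mu_3$. After a linear change of variables, the ellipticity ratio on this ball is at most $1+\varepsilon_d$, and we have just ruled this out. \qed

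\section{Appendix: The Proof of Lemma \ref{kernel}}\label{sec:app}

We use the rescaled notation of that lemma. By finite type, the local elliptic estimates up to the boundary of $O$ hold with uniform constants; for these we refer to \textsc{Gilbarg \& Trudinger} (2001) and \textsc{Lieberman} (2013). The two parts $S'$ and $S^+$ of the boundary are at distance at least $c$ from each other.

\smallskip\noindent$\bullet$
By Lemma \ref{chambers}, every point of $\overline O$ is joined to $S^+$ by a path in $\overline O$ of length at most $C$. There is therefore a constant $R$ with the following property. If $Q$ is a unit lattice cube and $Q^R$ is its $R$-neighborhood, then $\int_{O\cap Q}z^2\le C\int_{O\cap Q^R}|\nabla z|^2$ for all $z\in H^1(O)$ that vanish on $S^+$. The constant is uniform because only finitely many configurations occur. Summing over $Q$, and then using the local \textsc{Sobolev} inequality, we obtain for these $z$
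\begin{equation}\label{poinc}
\|z\|_{L^2(O)}+\|z\|_{L^{2d/(d-2)}(O)}\le C\,\|\nabla z\|_{L^2(O)} .
\end{equation}
Thus $-\Delta$, with \textsc{Dirichlet} condition on $S^+$ and \textsc{Neumann} condition on $S'$, has a positive, symmetric \textsc{Green} function, with $G(x,y)\le C|x-y|^{2-d}$.

Let $\zeta$ be a cut-off function that vanishes near $y$ and equals one outside $B(y,1)$. Test the equation for $G(\cdot,y)$ with $\zeta^2e^{2\lambda\min(|x-y|,T)}\,G(x,y)$. For a small constant $\lambda>0$, (\ref{poinc}) absorbs the terms produced by the exponential. Letting $T\to\infty$, we get $\int_{O\setminus B(y,1)}e^{2\lambda|x-y|}G(x,y)^2\,\dd x\le C$. The local estimates then give
\begin{equation}\label{G}
G(x,y)\le C\,|x-y|^{2-d}\,e^{-c|x-y|}.
\end{equation}

\noindent$\bullet$
For $y\in S'$ and $x\in S^+$, let $P(y,x)$ be the inward normal derivative of $G(\cdot,y)$ at $x$. Near $S^+$, the function $G(\cdot,y)$ is harmonic and has zero boundary values, so (\ref{G}) gives the upper bounds in (\ref{P}). The field $-\nabla G(\cdot,y)$ decays exponentially, and has a unit source at $y$ and no other flux through $S'$. Hence $P(y,\cdot)$ integrates to one.

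Comparison with the \textsc{Green} function of a fixed small neighborhood of $y$ in $\overline O$ shows that $G(\cdot,y)\ge c$ at an interior point near $y$, at distance at least $c$ from $\partial O$. If $|x-y|\le R$, the path of Lemma \ref{chambers}(b), pushed into the interior, gives a \textsc{Harnack} chain of length at most $C(R)$ from this point to an interior point near $x$. \textsc{Hopf}'s boundary lemma then yields $P(y,x)\ge c(R)$.

\smallskip\noindent$\bullet$
Finally, set $v(x):=\int_{S'}G(x,y)\,h(y)\,\sigma(\dd y)$. By (\ref{G}), $0\le v\le C\sup h$, and $v$ depends continuously on $h$ in the stated sense. The function $v$ is harmonic, vanishes on $S^+$, and has outward normal derivative $h$ on $S'$. The local \textsc{Schauder} estimates give $\|v\|_{1,\alpha}\le C\|h\|_\alpha$, and differentiation under the integral at $S^+$ gives (\ref{out}). \qed

\section*{Bibliography}
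\small
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

\textsc{Alessandrini, G.} (2012) Strong unique continuation for general elliptic equations in 2D. {\it Journal of Mathematical Analysis and Applications} {\bf 386}, 669-676.

\textsc{Aronson, D.G.} (1967) Bounds for the fundamental solution of a parabolic equation. {\it Bulletin of the American Mathematical Society} {\bf 73}, 890-896.

\textsc{Azzam, J. \& Mourgoglou, M.} (2019) Tangent measures of elliptic measure and applications. {\it Analysis \& PDE} {\bf 12}, 1891-1941.

\textsc{Barlow, M.T., \'Emery, M., Knight, F.B., Song, S. \& Yor, M.} (1998) Autour d'un th\'eor\`eme de Tsirelson sur des filtrations browniennes et non browniennes. {\it Lecture Notes in Mathematics} {\bf 1686}, 264-305.

\textsc{Barlow, M.T., Pitman, J.W. \& Yor, M.} (1989) On Walsh's Brownian motions. {\it Lecture Notes in Mathematics} {\bf 1372}, 275-293.

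\textsc{Bishop, C.J.} (1991) A characterization of Poissonian domains. {\it Arkiv f\"or Matematik} {\bf 29}, 1-24.

\textsc{Caffarelli, L.A., Fabes, E.B. \& Kenig, C.E.} (1981) Completely singular elliptic-harmonic measures. {\it Indiana University Mathematics Journal} {\bf 30}, 917-924.

\textsc{David, G. \& Mayboroda, S.} (2021) Good elliptic operators on Cantor sets. {\it Advances in Mathematics} {\bf 383}, 107687.

\textsc{Drasin, D. \& Pankka, P.} (2015) Sharpness of Rickman's Picard theorem in all dimensions. {\it Acta Mathematica} {\bf 214}, 209-306.

\textsc{Eremenko, A., Fuglede, B. \& Sodin, M.} (1994) Harmonic measure for three disjoint domains in $\R^n$. In {\it Linear and Complex Analysis Problem Book 3, Part II}. Lecture Notes in Mathematics {\bf 1574}.

\textsc{Eremenko, A. \& Lewis, J.L.} (1991) Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings. {\it Annales Academiae Scientiarum Fennicae, Series A I} {\bf 16}, 361-375.

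\textsc{Fukushima, M., Oshima, Y. \& Takeda, M.} (2011) {\it Dirichlet Forms and Symmetric Markov Processes.} Second edition, de Gruyter, Berlin.

\textsc{Gilbarg, D. \& Trudinger, N.S.} (2001) {\it Elliptic Partial Differential Equations of Second Order.} Springer-Verlag, Berlin.

\textsc{Ichiba, T., Karatzas, I., Prokaj, V. \& Yan, M.} (2015) Stochastic integral equations for Walsh semimartingales. arXiv:1505.02504, version of October 19, 2015.

\textsc{Lieberman, G.M.} (2013) {\it Oblique Derivative Problems for Elliptic Equations.} World Scientific, Singapore.

\textsc{Littman, W., Stampacchia, G. \& Weinberger, H.F.} (1963) Regular points for elliptic equations with discontinuous coefficients. {\it Annali della Scuola Normale Superiore di Pisa} {\bf 17}, 43-77.

\textsc{Miller, K.} (1974) Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. {\it Archive for Rational Mechanics and Analysis} {\bf 54}, 105-117.

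\textsc{Pli\'s, A.} (1963) On non-uniqueness in Cauchy problem for an elliptic second order differential equation. {\it Bulletin de l'Acad\'emie Polonaise des Sciences} {\bf 11}, 95-100.

\textsc{Rickman, S.} (1985) The analogue of Picard's theorem for quasiregular mappings in dimension three. {\it Acta Mathematica} {\bf 154}, 195-242.

\textsc{Tolsa, X. \& Volberg, A.} (2018) On Tsirelson's theorem about triple points for harmonic measure. {\it International Mathematics Research Notices} {\bf 2018}, 3671-3683.

\textsc{Tsirel'son, B.} (1997) Triple points: from non-Brownian filtrations to harmonic measures. {\it Geometric and Functional Analysis} {\bf 7}, 1096-1142.

\textsc{Walsh, J.B.} (1978) A diffusion with a discontinuous local time. {\it Ast\'erisque} {\bf 52-53}, 37-45.

\textsc{Watanabe, S.} (1999) The existence of a multiple spider martingale in the natural filtration of a certain diffusion in the plane. {\it Lecture Notes in Mathematics} {\bf 1709}, 277-290.

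\textsc{Yoneyama, K.} (1917) Theory of continuous set of points. {\it T\^ohoku Mathematical Journal} {\bf 12}, 43-158.

\end{document}
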